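\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,algorithm,algorithmic,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ep}{\epsilon}
\newcommand{\lam}{\lambda}
\newcommand{\vp}{\varphi}
\newcommand{\tO}{\widetilde O}
\newcommand{\gap}{\mathrm{gap}}
\newcommand{\fopt}{f_{\rm opt}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{pf}[1]{\noindent\textit{Proof of #1.}}{\hfill$\Box$\medskip}
\numberwithin{equation}{section}

\begin{document}

\title{Deterministic Coordinate Descent for Convex Optimization on Polytopes in Almost Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Coordinate descent methods on polytopes often need only a few passes over the data, but worst-case guarantees of this kind have required randomization. For a polytope spanned by $M$ points in $\R^d$ and relative accuracy $1/K$, the best deterministic first-order methods use about $K^{1/3}$ matrix-vector products, and this number is optimal. We show that randomization is not needed. For every $\eta>0$, we give a deterministic coordinate method that minimizes a smooth convex finite-sum loss over the polytope in $\tO(M(d+\sqrt{dK})K^{\eta}+dK^{C})$ arithmetic operations, where $C$ depends only on $\eta$. When $K\le d$ and $M\ge K^C$, this is the cost of reading the input, up to the factor $K^\eta$ and logarithms. The result covers $\ell_1$-constrained linear and logistic regression, hard-margin classification and minimum enclosing balls. We also solve dense $m\times n$ zero-sum games to accuracy $\ep$ deterministically in $\tO(mn\ep^{-\eta}+(m+n)\ep^{-C})$ operations.
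\end{abstract}

\section{Introduction}

Coordinate descent (CD) is a standard tool for large problems in statistics and machine learning \cite{wright,glmnet}. Mazumder and Wang \cite{mw} extended cyclic CD to polytopes given by a list of $M$ vertices. Their deterministic method, PolyCD, makes one pass over the data per cycle, and its away-step version needed only 10 to 50 cycles in their experiments. The proved bound is $O(MLD^2/\ep)$ cycles, for an $L$-smooth objective, a polytope of diameter $D$ and accuracy $\ep$. This leaves a basic question: \emph{can a deterministic method solve such problems, in the worst case, for the cost of a few passes over the data?}

We study this question for the problem
\begin{equation}\label{problem}
\min~~ f(x):=\sum_{j=1}^d f_j(x_j)\quad\text{s.t.}~~ x\in S:=\mathrm{conv}\{v^1,\dots,v^M\}\subset\R^d,
\end{equation}
where each $f_j:\R\to\R$ is convex with an $L$-Lipschitz derivative. Finite-sum problems on the simplex and $\ell_1$-constrained regression, the main examples in \cite{mw}, have this form. The coordinates correspond to observations, and the $v^i$ to columns of the data matrix. One pass costs $O(Md)$ operations. We write $K:=LD^2/\ep$.

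Table~\ref{table} shows what is known. Randomized methods need only the work of $\tO(1)$ passes when $K\le\min\{M,d\}$. Deterministic first-order methods have needed a number of passes polynomial in $K$. If the data are accessed through matrix-vector products, the exponent $1/3$ cannot be improved \cite{ks}. Our main result, Theorem~\ref{thm:main}, lowers this exponent to any $\eta>0$ when $K\le d$ and $M$ is at least a fixed power of $K$. Every deterministic algorithm must read $\Omega(Md)$ entries, so this is almost optimal.

\begin{table}[h]
\centering
\begin{tabular}{lll}
\hline
Method & Operations & Deterministic\\
\hline
PolyCD \cite{mw} & $M^2dK$ & yes\\
Frank-Wolfe \cite{fw,jaggi} & $MdK$ & yes\\
Accelerated gradient \cite{nesterov05} & $MdK^{1/2}$ & yes\\
Prox multi-point$^\dagger$ \cite{kos} & $MdK^{1/3}$ (products only) & yes\\
Sampling$^\dagger$ \cite{chw} & $(M+d)K$ & no\\
Variance reduction$^\dagger$ \cite{cjst} & $Md+\sqrt{Md(M+d)K}$ & no\\
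Ball acceleration$^\dagger$ \cite{cjjs} & $Md+Md^{2/3}K^{1/3}+dK$ & no\\
\hline
This paper & $M(d+\sqrt{dK})K^{\eta}+dK^{C}$ & yes\\
\hline
\end{tabular}
\caption{Costs up to logarithmic factors. Rows marked $\dagger$ concern the case $f(x)=\|x\|^2/2$, written as a bilinear game with accuracy $DK^{-1/2}$.}
\label{table}
\end{table}

Our method, \emph{lazy coordinate descent (LazyCD)}, works on the dual of \eqref{problem}, which has one constraint per vertex. A step in one dual coordinate costs $O(M)$. The difficulty is to find a useful coordinate without sampling and without paying $O(Md)$ for a gradient. We replace the barrier term of each vertex by a quadratic upper model, and refresh the model only when the slack of that vertex has moved. The curvature of the models is deliberately too large, so every refresh lowers the modeled objective. A logarithmic term in the barrier makes this decrease at least of order $1/M$ of the current error bound, up to logarithms. Hence an average vertex is refreshed only polylogarithmically many times while the error is halved. This allows the gradient of the model to be maintained in almost linear time.

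The results are theoretical, and they concern a new algorithm rather than PolyCD. They use fast rectangular matrix multiplication and exact arithmetic, and $C$ grows as $\eta$ decreases. We treat the data as dense, and the separability of $f$ is essential to our proof.

\subsection{Related literature}

\subsubsection{Frank-Wolfe and other full-gradient methods}
The Frank-Wolfe method \cite{fw,jaggi} needs $O(K)$ passes, and accelerated gradient descent on the weights needs $O(\sqrt{K\log M})$ \cite{nesterov05}. Karmarkar, O'Carroll and Sidford \cite{kos} solve hard-margin classification and zero-sum games to accuracy $\ep$ with $\tO(\ep^{-2/3})$ deterministic matrix-vector products. This matches the lower bound of Kornowski and Shamir \cite{ks}, and they leave improvements in running time open. The same cube-root complexity was recently obtained for smooth minimization on the $\ell_1$-ball \cite{ouyang,mbgm,loginov}. The lower bound does not apply to our algorithms, which use individual entries of the data.

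\subsubsection{Coordinate descent and randomized methods}
Cyclic CD can be polynomially slower than randomized CD \cite{nesterov12,sunye}. Greedy CD converges at least as fast as randomized CD, but on dense nonquadratic problems one greedy choice generally costs a full gradient \cite{nutini,stich}. Sublinear sampling methods for games go back to Grigoriadis and Khachiyan \cite{gk}, who also showed that deterministic methods must read a constant fraction of the matrix. The faster methods in \cite{chw,cjst,cjjs}, and the nearly linear time interior point method in \cite{blss}, rely on sampling or random sketches. For $M\ge d$, our leading term matches the variance reduction bound of \cite{cjst} up to $K^\eta$. Randomized methods remain faster when $K\gg d$, and their additive terms are smaller.

Several of our ingredients are known. The coordinate step is that of dual coordinate ascent \cite{sdca}. Upper models refreshed one term at a time appear in \cite{mairal}, lazy Hessian updates in \cite{karmarkar}, and Gram matrix updates for CD in \cite{glmnet}. Adding a logarithmic barrier to another regularizer is a device from online learning \cite{bcl}. Our outer loop is an accelerated proximal point method \cite{guler,frostig,catalyst}, and the localization behind Theorem~\ref{thm:linear} follows \cite{gh}. Lemma~\ref{lem:compress} is related to deterministic sketching \cite{liberty} and weak regularity \cite{flz}. To our knowledge, the count of refreshes in Theorem~\ref{thm:lazy} and the resulting deterministic running times are new.

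\subsection{Notations and preliminaries}

We write $\|\cdot\|$ for the Euclidean norm and the spectral norm, $\Delta_M$ for the standard simplex in $\R^M$, and $V:=[v^1,\dots,v^M]$. The $v^i$ need not be distinct or extreme. The optimal value of \eqref{problem} is $\fopt$, and $f^*$ is the convex conjugate of $f$. We are given $L$, a bound $D$ on the diameter of $S$, and $\ep$ such that $K\ge2$. Accuracy is measured by the Frank-Wolfe gap
\[
\gap(x):=\max_{i}\la\nabla f(x),x-v^i\ra\ \ge\ f(x)-\fopt .
\]
Arithmetic operations, comparisons and square roots have unit cost. So do evaluations of the univariate functions $f_j'$ and $f_j^*$, and of the proximal map of $f_j^*$. The notation $\tO$ hides powers of $\log(MK)$ and constants, both of which may depend on $\eta$. We use the following result of Lotti and Romani.

\begin{lemma}[\cite{lr}]\label{lem:mm}
For every $\eta>0$ there is an integer $k=k(\eta)\ge2$ such that the product of an $N\times N^k$ matrix and an $N^k\times N$ matrix can be computed deterministically in $O(N^{k+1+\eta})$ operations.
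\end{lemma}

We begin with one pass that removes useless points. Let $g:=\nabla f(v^1)$, let $i_0$ minimize $\la g,v^i\ra$, and discard every $v^i$ with $\la g,v^i-v^{i_0}\ra>LD^2$. A discarded point satisfies $\la\nabla f(x),v^i-v^{i_0}\ra>0$ for all $x\in S$, so it never attains the maximum in $\gap(x)$. We may therefore assume that
\begin{equation}\label{prune}
|\la\nabla f(x),x'-x''\ra|\le 2LD^2\qquad\text{for all } x,x',x''\in S .
\end{equation}
Throughout, $q=O(\log(MK))$ is the least integer with
\begin{equation}\label{q}
q\ge 11+\ln(80K)\qquad\text{and}\qquad 2^q\ge21q^2M .
\end{equation}
In particular, $q\ge16$.

Section~\ref{sec:lazy} presents LazyCD and bounds its numbers of steps and refreshes. Section~\ref{sec:acc} gives the complete method and its running time. Section~\ref{sec:app} discusses applications, including zero-sum games. The proofs are in the appendices.

\section{Lazy coordinate descent algorithm (LazyCD)}\label{sec:lazy}

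The method works in stages. A stage receives $\sigma\in(\ep/8,LD^2/4]$ and $x^0\in S$ with $\gap(x^0)\le8\sigma$. It must return a point with gap at most $4\sigma$. Set
\[
n:=d+1,\qquad \mu:=\frac{\sigma}{10LD^2}\in\Big(\frac1{80K},\frac1{40}\Big],\qquad \beta:=\max\{\mu,1/n\}.
\]
The dual variable is $w=(\nu,(D/\sigma)y)\in\R^n$, with $\nu\in\R$ and $y\in\R^d$. Let $a_i:=(1,(v^i-x^0)/D)$, so that $\|a_i\|^2\le2$. The \emph{slack} of vertex $i$ is
\[
s_i=s_i(w):=\la a_i,w\ra=\nu+\la v^i-x^0,y\ra/\sigma .
\]
The stage minimizes $\Phi(w):=h(w)+\sum_{i=1}^M\vp(s_i(w))$, where
\begin{equation}\label{hphi}
h(w):=\nu+\frac\mu2\nu^2+\frac{f^*(y)-\la x^0,y\ra+f(x^0)}{\sigma},
\qquad
\vp(s):=\frac1M\Big(\frac{s^{-q}}q-\ln s\Big),
\end{equation}
and $\vp(s):=+\infty$ for $s\le0$. The constant $f(x^0)$ is needed only in the analysis. The function $h$ is separable and $\mu$-strongly convex, so $\Phi$ has a unique minimizer $w^*$. We will use
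\[
\ell(s):=-\vp'(s)=\frac{s^{-1}+s^{-q-1}}M,\qquad \vp''(s)=\frac{s^{-2}+(q+1)s^{-q-2}}M .
\]
The numbers $\ell(s_i)$ serve as the weights of the vertices. The power term in $\vp$ keeps the slacks away from zero, and the logarithmic term ensures that $\vp''(s)\ge1/(Ms^2)$.

LazyCD is applied to proximal subproblems. Given a center $z\in\R^n$, let
\[
H(w):=h(w)+\frac\beta2\|w-z\|^2,\qquad \Psi(w):=H(w)+\sum_{i=1}^M\vp(s_i(w)).
\]
The algorithm keeps a \emph{reference slack} $r_i>0$ for each vertex, and descends on the model
\[
U:=H(w)+\sum_{i=1}^MQ(s_i;r_i),\qquad Q(s;r):=\vp(r)+\vp'(r)(s-r)+2\vp''(r)(s-r)^2 .
\]
Define
\begin{equation}\label{p}
e_i:=\vp''(r_i)(s_i-r_i)^2,\qquad \hat\lam_i:=\ell(r_i)-4\vp''(r_i)(s_i-r_i),\qquad p:=\sum_{i=1}^M\hat\lam_ia_i .
\end{equation}
The gradient of $\sum_iQ(s_i;r_i)$ with respect to $w$ is $-p$.

Split the $n$ coordinates into $\lceil1/\beta\rceil$ blocks, each of size at most $2\beta n$. A subscript $b$ denotes restriction to block $b$, and we write $H(w)=\sum_bH_b(w_b)$. Let
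\[
L_b:=4\sum_{i=1}^M\vp''(r_i)\|a_{i,b}\|^2,\qquad c_b:=1+\frac{2L_b}\beta,\qquad
G_b(p):=H_b(w_b)-\la p_b,w_b\ra+H_b^*(p_b)\ge0 .
\]
The quantity $G_b(p)$ is the duality gap of block $b$. It can be computed in $O(1)$ operations per coordinate.

\begin{algorithm}[H]
\caption{Lazy coordinate descent (LazyCD) for minimizing $\Psi$}\label{alg:lazy}
\begin{algorithmic}
\STATE Start from $w$ and an error bound $\Gamma$. Set $\rho=\Gamma/(6000q^3)$, $\gamma=\beta\rho/20$, and $r_i=s_i(w)$ for all $i$.
\STATE Repeat:
\STATE\quad 1. (Estimate) Compute $\tilde p$ with $\|\tilde p-p\|^2\le\beta\gamma$.
\STATE\quad 2. (Scan) Find the next block $b$, in cyclic order, with $G_b(\tilde p)\ge3\gamma c_b$. If there is none, return $w$.
\STATE\quad 3. (Step) Compute $p_b$ exactly, and the minimizer $\hat w_b$ of $H_b(\cdot)-\la p_b,\cdot\ra$. Set
\[
w_b\leftarrow w_b+\alpha(\hat w_b-w_b),\qquad\alpha=\gamma/G_b(p),
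\]
\qquad and update all the slacks.
\STATE\quad 4. (Refresh) For every $i$ with $e_i>\rho/M$, set $r_i\leftarrow s_i$.
\end{algorithmic}
\end{algorithm}

\subsection{Convergence guarantees}

\begin{theorem}\label{thm:lazy}
(Steps and refreshes) Suppose the input of Algorithm~\ref{alg:lazy} satisfies $\Psi(w)\le20q$ and $\Psi(w)-\min\Psi\le\Gamma$, with $0<\Gamma\le21q$. Then:

(1) The algorithm stops after $O(q^3/\beta)$ steps and $O(q^3M)$ refreshes of single vertices.

(2) Its output $w'$ satisfies $\Psi(w')\le\Psi(w)$ and $\Psi(w')-\min\Psi\le\Gamma/2$.

(3) At the start of every iteration, $\hat\lam\ge0$ and $\|\hat\lam\|_1\le200q^2$.
\end{theorem}

A step costs $O(\beta Mn)$, and a refresh costs $O(n+q)$, including the update of the numbers $L_b$. By part (1), all steps and refreshes together cost $\tO(Mn)$. It remains to compute the estimates $\tilde p$ at a similar total cost.

\section{LazyCD with acceleration}\label{sec:acc}

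When $\mu<1/n$, the proximal term is stronger than the curvature of $h$. We then use an accelerated outer loop, which needs $O(\sqrt{\beta/\mu})$ subproblems to halve the error. A stage starts from the point $w^{\rm in}$ given by $y=\nabla f(x^0)$ and $\nu=1+\gap(x^0)/\sigma$.

\begin{algorithm}[H]
\caption{LazyCD with acceleration for problem \eqref{problem}}\label{alg:acc}
\begin{algorithmic}
\STATE Start from any of the points $v^i$ as $x^0$, and $\sigma=LD^2/4$.
\STATE While $8\sigma>\ep$:
\STATE\quad Set $w=w^{\rm in}$, $\Lambda=q$, $\theta=\sqrt{\mu/\beta}$ and $N=\lceil6/\theta\rceil$.
\STATE\quad While $\Lambda>\mu^3/(32q^2)$:
\STATE\qquad Set $w^0=u^0=w$ and $\delta=\Lambda/(25N^2)$. For $k=1,\dots,N$:
\STATE\qquad\quad Set $z^k=(1-\theta)w^{k-1}+\theta u^{k-1}$.
\STATE\qquad\quad Starting from $w^{k-1}$, call Algorithm~\ref{alg:lazy} with center $z^k$ for $\Gamma=21q,\,21q/2,\,21q/4,\dots$,
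\STATE\qquad\quad as long as $\Gamma>\delta$. Let $w^k$ be the last output.
\STATE\qquad\quad Set $u^k=u^{k-1}+(w^k-z^k)/\theta$.
\STATE\qquad Set $w=\frac1N\sum_{k=0}^{N-1}w^k$ and halve $\Lambda$.
\STATE\quad Set $\lam_i=\ell(s_i(w))/\sum_j\ell(s_j(w))$ for all $i$. Set $x^0=V\lam$ and halve $\sigma$.
\STATE Return $\lam$.
\end{algorithmic}
\end{algorithm}

We compute $\tilde p$ in one of two ways. If $n$ is at most a fixed power of $Kq$, we maintain the Gram matrix $\sum_i\vp''(r_i)a_ia_i^\top$, from which $p$ can be computed exactly. The refreshes of one iteration are processed together by Lemma~\ref{lem:mm}. If $n$ is larger, we compress small groups of the vectors $a_i$ once per stage. The few terms of $p$ with a large weight $\hat\lam_i$ are then summed exactly, and the others are summed in compressed form.

\subsection{Computational guarantees}

\begin{theorem}\label{thm:main}
(Convex, almost linear time) For every $\eta\in(0,1)$ there is a constant $C=C(\eta)$ and a deterministic implementation of Algorithm~\ref{alg:acc} that returns $\lam\in\Delta_M$ with $\gap(V\lam)\le\ep$ in
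\begin{equation}\label{time}
\mathcal T(K):=\tO\Big(M\big(d+\sqrt{dK}\big)K^{\eta}+dK^{C}\Big)
\end{equation}
operations, where $K=LD^2/\ep$.
\end{theorem}

Theorem~\ref{thm:main} makes no assumption on the geometry of $S$. If $K\le d$ and $M\ge K^C$, the bound is $\tO(MdK^\eta)$. The factor $Md$ is necessary, by an adversary argument like the one in \cite{gk}.

\begin{proposition}\label{prop:lower}
Let $M\ge20$ and $K=8$. Every deterministic algorithm that returns $\lam\in\Delta_M$ with $f(V\lam)-\fopt\le\ep$ reads at least $Md/4$ entries of $V$ on some instance.
\end{proposition}

Under a growth condition, the dependence on $\ep$ becomes logarithmic.

\begin{theorem}\label{thm:linear}
(Quadratic growth, linear rate) Let $k\ge1$ and $\kappa\ge1$ be given. Suppose that for every $\lam\in\Delta_M$ there is an optimal $\lam^*\in\Delta_M$ with at most $k$ nonzero entries such that
\begin{equation}\label{growth}
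LD^2\|\lam-\lam^*\|_1^2\le\kappa\,(f(V\lam)-\fopt).
\end{equation}
Then $\lam\in\Delta_M$ with $f(V\lam)-\fopt\le\ep$ can be found deterministically in $O\big(\mathcal T(2(k+1)^2\kappa)\log K\big)$ operations.
\end{theorem}

For example, suppose the $v^i$ are the vertices of $S$ and $f$ is $\mu_f$-strongly convex, as in the linear convergence theorem of \cite{mw}. Then \eqref{growth} holds with $\kappa=8LD^2/(\mu_f\psi_S^2)$, where $\psi_S$ is the facial distance \cite{pena,mw}. One can take $k$ to be the number of vertices of the smallest face containing the solution.

\section{Applications}\label{sec:app}

\subsection{Optimization on the unit simplex}
Let $A\in\R^{d\times M}$. Minimizing $\sum_jf_j((A\lam)_j)$ over $\lam\in\Delta_M$ is problem \eqref{problem} with $V=A$. We can take $D$ to be twice the largest column norm of $A$. The choice $f(x)=\|x-b\|^2/2$ gives the Euclidean projection of $b$ onto a polytope.

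\subsection{Optimization on the $\ell_1$-norm ball}
Consider regression with $d$ observations and $M/2$ features, where each feature column $X_i$ has norm at most $\sqrt d$. Suppose the loss is an average of $1$-smooth losses, such as the squared or logistic loss, and the coefficients have $\ell_1$-norm at most $R$. The points $v^i$ are $\pm RX_i$, with $L=1/d$ and $D=2R\sqrt d$. Hence $K=4R^2/\ep$. For $\ep\ge R^2/d$ the cost is $\tO(MdK^\eta+dK^C)$, whatever the correlations between the features.

\subsection{Hard-margin classification and minimum enclosing balls}
Let the $v^i$ be examples of norm at most one, multiplied by their labels, and suppose they have margin at least $\zeta$. Take $f(x)=\|x\|^2/2$. Every $x\in S$ has $\|x\|\ge\zeta$. So $\gap(x)\le\delta\zeta^2$ implies $\la x/\|x\|,v^i\ra\ge(1-\delta)\zeta$ for all $i$. Theorem~\ref{thm:main} applies with $K=4/(\delta\zeta^2)$.

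Now let $R$ be the radius of the smallest ball containing the $v^i$. Translate so that $v^1=0$, and let $R_0:=\max_i\|v^i\|\le2R$. Minimize $f(x,x_{d+1})=\|x\|^2-R_0x_{d+1}$ over the convex hull of the points $(v^i,\|v^i\|^2/R_0)$. The gap equals $\max_i\|x-v^i\|^2+f(x,x_{d+1})$. Moreover, $-f$ is the variance of a distribution on the points, so it is at most $R^2$. Taking $\ep=\delta R_0^2/4$ gives an enclosing ball of squared radius at most $(1+\delta)R^2$. Here $L=2$, $D^2=5R_0^2$ and $K=40/\delta$.

\subsection{Zero-sum games}
Margin maximization in boosting is a zero-sum game on two simplices. Its objective is neither smooth nor separable. However, the compression used in Section~\ref{sec:acc} also derandomizes the algorithm of \cite{gk}.

\begin{theorem}\label{thm:games}
For every $\eta\in(0,1)$ there is a constant $C=C(\eta)$ with the following property. Given $A\in[-1,1]^{m\times n}$ with $m,n\ge2$, and $\ep\in(0,1)$, a deterministic algorithm finds $x\in\Delta_n$ and $y\in\Delta_m$ with
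\[
\max_i(Ax)_i-\min_j(A^\top y)_j\le\ep
\]
in $\tO(mn\ep^{-\eta}+(m+n)\ep^{-C})$ operations. Here $\tO$ hides powers of $\log(mn/\ep)$.
\end{theorem}

For comparison, the matrix-vector products in \cite{kos} cost $\tO(mn\ep^{-2/3})$.

\appendix

\section{Proof of Theorem~\ref{thm:lazy}}

We first bound the slacks on a level set of $\Phi$, and then compare $\vp$ with its model.

\begin{lemma}\label{lem:level}
(1) We have $11-q\le\Phi(w^*)\le\Phi(w^{\rm in})\le11$.

(2) If $\Phi(w)\le20q$, then $\nu>0$, $s_i\ge1/2$ for all $i$, $\sum_i\ell(s_i)\le50q^2$ and $\sum_i\vp''(s_i)\le100q^3$.
\end{lemma}

\begin{pf}{Lemma~\ref{lem:level}}
Let $B$ be the last term of $h$ in \eqref{hphi}. At $w^{\rm in}$ we have $B=0$, $1\le\nu\le9$ and $s_i\ge1$ for all $i$. Hence $\Phi(w^{\rm in})\le9+81/80+1/q\le11$.

Now let $\Phi(w)$ be finite. Since $x^0\in S$, the number $\nu$ is a convex combination of the slacks, so $\nu>0$. Since $f^*$ is $(1/L)$-strongly convex, $B\ge\|y-\nabla f(x^0)\|^2/(2L\sigma)$. In particular $h(w)>0$. By \eqref{prune},
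\[
s_i\le\nu+\frac{2LD^2}\sigma+\frac{D\|y-\nabla f(x^0)\|}\sigma\le\nu+B+\frac{5LD^2}{2\sigma}\le h(w)+\frac1\mu .
\]
Thus $\ln s_i\le\ln(1/\mu)+h(w)$, and \eqref{q} gives
\[
\Phi(w)\ge11-q+\frac1{qM}\sum_{i}s_i^{-q}.
\]
This proves (1). If $\Phi(w)\le20q$, it also gives $\frac1M\sum_is_i^{-q}\le21q^2$. Then $s_i^{-q}\le2^q$ by \eqref{q}, so $s_i\ge1/2$. Therefore $\sum_i\ell(s_i)\le2+42q^2\le50q^2$ and $\sum_i\vp''(s_i)\le4+84(q+1)q^2\le100q^3$.
\end{pf}

\begin{lemma}\label{lem:model}
Let $r>0$, $e:=\vp''(r)(s-r)^2$ and $\hat\lam:=\ell(r)-4\vp''(r)(s-r)$.

(1) If $|s-r|\le r/(2q)$, then $\vp''(s)/\vp''(r)$ and $\ell(s)/\ell(r)$ lie in $[1/2,2]$, and $Q(s;r)\ge\vp(s)+e$.

(2) If $|s-r|\le r/(16q)$, then $0<\hat\lam\le4\ell(s)$, and for all $s'\in\R$,
\[
\vp(s')\ge\vp(s)-\hat\lam(s'-s)-49e .
\]
\end{lemma}

\begin{pf}{Lemma~\ref{lem:model}}
(1) Both ratios are convex combinations of powers $(s/r)^{-j}$ with $1\le j\le q+2$. For these, $j|\ln(s/r)|\le(q+2)/(2q-1)<\ln2$. By Taylor's theorem, $\vp(s)\le\vp(r)+\vp'(r)(s-r)+e=Q(s;r)-e$.

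(2) By part (1), $\vp'$ changes by at least $4\vp''(r)|s-r|$ between $r$ and $r+8(s-r)$. So some $\hat s$ between these two points satisfies $\ell(\hat s)=\hat\lam$. Hence $0<\hat\lam\le2\ell(r)\le4\ell(s)$. Since $|s-\hat s|\le7|s-r|$, Taylor's theorem gives $\vp(s)\le\vp(\hat s)-\hat\lam(s-\hat s)+49e$. Convexity gives $\vp(s')\ge\vp(\hat s)-\hat\lam(s'-\hat s)$. Combining the two inequalities proves the claim.
\end{pf}

We also need a comparison of block gaps. As a function of $p_b$, $G_b$ is nonnegative and has a $(1/\beta)$-Lipschitz gradient, because $H_b$ is $\beta$-strongly convex. Hence $\|\nabla G_b\|^2\le2G_b/\beta$, and for all $p,p'$,
\begin{equation}\label{compare}
G_b(p)\le G_b(p')+\|\nabla G_b(p')\|\,\|p_b-p_b'\|+\frac{\|p_b-p'_b\|^2}{2\beta}\le2G_b(p')+\frac{\|p_b-p_b'\|^2}\beta .
\end{equation}

\subsection{Proof of Theorem~\ref{thm:lazy} (1) and (3)}

We show by induction that every iteration starts with
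\begin{equation}\label{invariant}
U\le20q,\qquad r_i\ge1/2\quad\text{and}\quad e_i\le\rho/M\quad\text{for all } i .
\end{equation}
Initially $U=\Psi(w)\ge\Phi(w)$ and $e_i=0$, so \eqref{invariant} follows from Lemma~\ref{lem:level}.

Assume \eqref{invariant}. Since $\vp''(r_i)\ge1/(Mr_i^2)$ and $\rho\le21/(6000q^2)$,
\begin{equation}\label{window}
|s_i-r_i|\le\sqrt\rho\,r_i\le r_i/(16q).
\end{equation}
By Lemma~\ref{lem:model} (1), $\Phi(w)\le\Psi(w)\le U\le20q$. Part (3) of the theorem now follows from Lemma~\ref{lem:level} (2) and Lemma~\ref{lem:model} (2).

Suppose block $b$ is selected. By \eqref{compare}, $3\gamma c_b\le G_b(\tilde p)\le2G_b(p)+\gamma$. Hence $G_b(p)\ge\gamma c_b$ and $\alpha\le1/c_b\le1$. Let $\Delta w:=\alpha(\hat w_b-w_b)$. Strong convexity gives $\|\hat w_b-w_b\|^2\le2G_b(p)/\beta$, so
\begin{equation}\label{steplength}
\|\Delta w\|^2\le2\alpha\gamma/\beta\le\rho/10 .
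\end{equation}
By convexity of $H_b$, the step changes $U$ by at most
\[
H_b(w_b+\Delta w)-H_b(w_b)-\la p_b,\Delta w\ra+\frac{L_b}2\|\Delta w\|^2\le-\alpha G_b(p)+\frac{\alpha L_b}\beta\gamma\le-\frac\gamma2 .
\]
By \eqref{steplength}, each slack changes by at most $\sqrt{\rho/5}\le\sqrt\rho\,r_i$. So $|s_i-r_i|\le r_i/(8q)$ after the step, and Lemma~\ref{lem:model} (1) still applies. It gives $\Phi(w)\le\Psi(w)\le U\le20q$, so the new slacks are at least $1/2$. It also shows that refreshing vertex $i$ lowers $U$ by
\[
Q(s_i;r_i)-\vp(s_i)\ge e_i>\rho/M .
\]
After the refreshes, \eqref{invariant} holds again.

The value $U$ starts at most $\Gamma$ above $\min\Psi$ and never falls below $\min\Psi$. So there are at most $2\Gamma/\gamma=O(q^3/\beta)$ steps and at most $M\Gamma/\rho=6000q^3M$ refreshes.

\subsection{Proof of Theorem~\ref{thm:lazy} (2)}

The inequality $\Psi(w')\le\Psi(w)$ holds because $\Psi\le U$ throughout and $U$ decreases. From now on, all quantities are evaluated at the output $w'$. By Lemmas~\ref{lem:level} and~\ref{lem:model}, $\sum_bL_b\le8\sum_i\vp''(r_i)\le1600q^3$. There are at most $2/\beta$ blocks, so $\sum_bc_b\le3300q^3/\beta$. No block passes the test, so \eqref{compare} gives
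\[
\sum_bG_b(p)\le6\gamma\sum_bc_b+\gamma\le7\gamma\sum_bc_b\le1155q^3\rho\le\Gamma/4 .
\]
By \eqref{window}, Lemma~\ref{lem:model} (2) and $\sum_ie_i\le\rho$, every $u\in\R^n$ satisfies
\[
\Psi(u)\ge H(u)+\sum_i\vp(s_i)-\la p,u-w'\ra-49\rho\ge\Psi(w')-\sum_bG_b(p)-49\rho .
\]
Since $49\rho\le\Gamma/4$, we obtain $\Psi(w')-\min\Psi\le\Gamma/2$. \hfill$\Box$

\section{Proofs for Section~\ref{sec:acc}}

The first lemma shows that the outer loop minimizes $\Phi$. The second shows that this yields a point with small gap.

\begin{lemma}\label{lem:acc}
Suppose a stage of Algorithm~\ref{alg:acc} starts with $\gap(x^0)\le8\sigma$. Then every call to Algorithm~\ref{alg:lazy} in this stage satisfies the assumptions of Theorem~\ref{thm:lazy}, and $\Phi(w)-\Phi(w^*)\le\Lambda$ whenever $\Lambda$ is tested.
\end{lemma}

\begin{pf}{Lemma~\ref{lem:acc}}
For $\Lambda=q$ the bound follows from Lemma~\ref{lem:level} (1). Assume it for the current $\Lambda\le q$. Let $\Psi_k$ be the function $\Psi$ with center $z^k$, and put
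\[
F_k:=\Phi(w^k)-\Phi(w^*),\qquad R_k:=\frac\mu2\|u^k-w^*\|^2,\qquad E_k:=F_k+R_k .
\]
We prove by induction that, for $0\le k\le N$,
\begin{equation}\label{energy}
E_k+\theta\sum_{j<k}F_j\le(2+k/N)\Lambda .
\end{equation}
For $k=0$ this follows from strong convexity. Assume it for $k-1$, so that $E_{k-1}\le3\Lambda$. Since $\beta\theta^2=\mu$ and $\mu\|w^{k-1}-w^*\|^2\le2F_{k-1}$,
\[
\Psi_k(w^{k-1})=\Phi(w^{k-1})+\frac\mu2\|w^{k-1}-u^{k-1}\|^2\le\Phi(w^*)+3E_{k-1}\le11+9q\le20q .
\]
Also $\min\Psi_k\ge\Phi(w^*)\ge-q$. So the first call is valid. By Theorem~\ref{thm:lazy} (2), the later calls are valid too, and $\Psi_k(w^k)\le\min\Psi_k+\delta$.

Let $\bar w$ minimize $\Psi_k$, so that $\frac\beta2\|w^k-\bar w\|^2\le\delta$. Let $\xi:=(1-\theta)w^{k-1}+\theta w^*$. Then $\xi-z^k=\theta(w^*-u^{k-1})$ and $\xi-w^k=\theta(w^*-u^k)$. Convexity of $\Phi$ and strong convexity of $\Psi_k$ give
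\begin{align*}
\Phi(w^*)+(1-\theta)F_{k-1}+R_{k-1}&\ge\Psi_k(\xi)\ge\Psi_k(\bar w)+\frac\beta2\|\xi-\bar w\|^2\\
&\ge\Phi(w^k)-\delta+R_k-2\sqrt{\delta R_k}.
\end{align*}
Hence
\[
E_k\le E_{k-1}-\theta F_{k-1}+\delta+2\sqrt{\delta E_k}.
\]
As $E_{k-1}\le3\Lambda$ and $\delta\le\Lambda/25$, this forces $E_k\le4\Lambda$. Then $\delta+2\sqrt{\delta E_k}\le\Lambda/(25N^2)+4\Lambda/(5N)\le\Lambda/N$, which proves \eqref{energy}. By convexity, the average of $w^0,\dots,w^{N-1}$ has error at most $3\Lambda/(\theta N)\le\Lambda/2$.
\end{pf}

\begin{lemma}\label{lem:recover}
Suppose $\gap(x^0)\le8\sigma$ and $\Phi(w)-\Phi(w^*)\le\mu^3/(32q^2)$. Let $\lam\in\Delta_M$ be proportional to $(\ell(s_i(w)))_i$. Then $\gap(V\lam)\le4\sigma$.
\end{lemma}

\begin{pf}{Lemma~\ref{lem:recover}}
We first consider the exact minimizer. Let $\nu^*$, $y^*$ and $s_i^*$ correspond to $w^*$. Put $m:=\sum_i\ell(s_i^*)$, $\bar\lam_i:=\ell(s_i^*)/m$ and $\bar x:=V\bar\lam$. The optimality condition $\sum_i\ell(s_i^*)a_i\in\partial h(w^*)$ says that
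\[
m=1+\mu\nu^*\ge1,\qquad y^*=\nabla f(x^\circ),\quad\text{where } x^\circ:=x^0+m(\bar x-x^0).
\]
The affine function $s(x):=\nu^*+\la x-x^0,y^*\ra/\sigma$ satisfies $s(v^i)=s_i^*>0$. Since $t^{-q}\le t^{-1}+t^{-q-1}$ for $t>0$,
\[
s(\bar x)=\frac1m\sum_i\ell(s_i^*)s_i^*=\frac1m\Big(1+\frac1M\sum_i(s_i^*)^{-q}\Big)\le\frac{1+m}m\le2 .
\]
Hence $\la y^*,\bar x-v^i\ra\le2\sigma$ for all $i$. Monotonicity of $\nabla f$, applied at $x^0$ and $x^\circ$, gives
\[
\la y^*,x^0-\bar x\ra\le\la\nabla f(x^0),x^0-\bar x\ra\le8\sigma .
\]
So $\nu^*=s(x^0)\le s(\bar x)+8\le10$, and $\|x^\circ-\bar x\|\le(m-1)D\le10\mu D$. It follows that $\gap(\bar x)\le2\sigma+10\mu LD^2=3\sigma$.

We now pass from $w^*$ to $w$. Strong convexity gives $\|w-w^*\|\le\mu/(4q)$. The slacks at both points are at least $1/2$, and $|(\ln\ell)'|\le2(q+1)$ on $[1/2,\infty)$. Hence $|\ln\ell(s_i(w))-\ln\ell(s_i^*)|\le\mu$, and $\|\lam-\bar\lam\|_1\le e^{2\mu}-1\le3\mu$. So $x:=V\lam$ satisfies $x-\bar x=\tau(x'-x'')$ for some $x',x''\in S$ and $0\le\tau\le3\mu/2$. By \eqref{prune}, for every $i$,
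\begin{align*}
\la\nabla f(x),x-v^i\ra&=\la\nabla f(\bar x),\bar x-v^i\ra+\la\nabla f(x)-\nabla f(\bar x),x-v^i\ra+\la\nabla f(\bar x),x-\bar x\ra\\
&\le3\sigma+3\tau LD^2\le4\sigma .
\end{align*}
This proves the lemma.
\end{pf}

\subsection{Proof of Theorem~\ref{thm:main}}

By \eqref{prune}, the first stage starts with $\gap(x^0)\le8\sigma$. Lemmas~\ref{lem:acc} and~\ref{lem:recover} show that this inequality is preserved from stage to stage. So the output has gap at most $\ep$.

There are $O(q)$ stages, each with $O(q)$ values of $\Lambda$. Each value gives $N=O(1+\sqrt{K/d})$ subproblems, and each subproblem takes $O(q)$ calls to Algorithm~\ref{alg:lazy}. The total is $\tO(1+\sqrt{K/d})$ calls. The work outside the calls is $\tO(Mn)$ per call. It therefore suffices to implement one call in
\begin{equation}\label{percall}
\tO\big(MnK^\eta+nK^{O(1)}\big)
\end{equation}
operations, where the exponent $O(1)$ depends only on $\eta$.

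We store the values $s_i$, $\ell(r_i)$, $\vp''(r_i)$ and $L_b$. Initializing them costs $\tO(Mn)$, and a refresh costs $O(n+q)$. Apart from the estimate and the refreshes, an iteration costs $O(\beta Mn+n)$; here we use $\beta n\ge1$. Since $1/\beta\le80K$, Theorem~\ref{thm:lazy} (1) bounds all this work by $\tO(Mn+nK)$.

It remains to implement the estimates. Every call has $\Gamma>\delta>\mu^3/(800q^2N^2)$, where $N\le7/\sqrt\mu$ and $\beta\ge\mu>1/(80K)$. So there is an absolute integer constant $c$ such that $t:=\lceil Kq\rceil^c$ satisfies, in every call,
\[
t\ge1/\beta\qquad\text{and}\qquad400q^2/t\le\sqrt{\beta\gamma}.
\]
Let $\eta_1:=\eta/(7c)$ and $k_1:=k(\eta_1)$, in the notation of Lemma~\ref{lem:mm}. We consider two cases.

$(i)$ Suppose $n\ge t^{7k_1}$. We preprocess $a_1,\dots,a_M$ by Lemma~\ref{lem:compress}, with $\eta_1$ in place of $\eta$. This costs $O((M+t^7)n\lceil Kq\rceil^\eta)$. By Theorem~\ref{thm:lazy} (3), the query $\hat\lam$ returns $\tilde p$ with $\|\tilde p-p\|\le400q^2/t\le\sqrt{\beta\gamma}$. A query costs $O(\beta(M+t^7)n)$, and there are $\tO(1/\beta)$ queries. This gives \eqref{percall}.

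$(ii)$ Suppose $n<t^{7k_1}$. We maintain
\[
W:=4\sum_i\vp''(r_i)a_ia_i^\top,\qquad p^0:=\sum_i\big(\ell(r_i)+4\vp''(r_i)r_i\big)a_i .
\]
By \eqref{p}, $p=p^0-Ww$, so we can take $\tilde p=p$ at cost $O(n^2)$. Let $\eta_2:=\eta/(7ck_1)$ and $k_2:=k(\eta_2)$. If $j$ vertices are refreshed in an iteration, then updating $p^0$ costs $O(jn)$, and $W$ changes by the product of an $n\times j$ matrix and a $j\times n$ matrix. Splitting the inner dimension into pieces of length $n^{k_2}$, Lemma~\ref{lem:mm} computes this product in $O(jn^{1+\eta_2}+n^{k_2+2})$ operations. The initialization is the case $j=M$. By Theorem~\ref{thm:lazy} (1), the total cost is
\[
\tO\big(Mn^{1+\eta_2}+Kn^{k_2+2}\big).
\]
Since $n<\lceil Kq\rceil^{7ck_1}$, we have $n^{\eta_2}\le\lceil Kq\rceil^\eta$ and $n^{k_2+2}=\tO(K^{O(1)})$. This again gives \eqref{percall}. \hfill$\Box$

\subsection{Proof of Proposition~\ref{prop:lower}}

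Let $f(x)=\|x-b\|^2/2$, where every entry of $b$ is $d^{-1/2}$. Let $L=D=1$ and $\ep=1/8$. Run the algorithm on $V=0$, and suppose it reads fewer than $Md/4$ entries. Then more than $M/2$ columns are at least half unread, and one of them has output weight at most $2/M$. Set the unread entries of this column to $d^{-1/2}$. The output $\lam$ does not change, and the diameter is at most one. On the new instance $\fopt\le1/4$, while $f(V\lam)\ge(1-2/M)^2/2>1/4+\ep$. \hfill$\Box$

\subsection{Proof of Theorem~\ref{thm:linear}}

Theorem~\ref{thm:main} with $K=2$ gives a starting point with error at most $LD^2/2$. Suppose $f(V\lam)-\fopt\le\Gamma$, and let $r:=\sqrt{\kappa\Gamma/(LD^2)}$. Then $\|\lam-\lam^*\|_1\le r$ for some $\lam^*$ as in \eqref{growth}. Put $\lam^-_i:=\max\{\lam_i-r,0\}$, so that $\lam^*\ge\lam^-$. The removed mass satisfies
\[
0<m:=\sum_i\min\{\lam_i,r\}\le kr+\sum_{i:\lam_i^*=0}\lam_i\le(k+1)r .
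\]
The polytope $V\lam^-+mS$ lies in $S$, contains $V\lam^*$, and has diameter at most $(k+1)rD$. Its $M$ generating points can be formed in $O(Md)$ operations. Applying Theorem~\ref{thm:main} to it with accuracy $\Gamma/2$ costs $\mathcal T(2(k+1)^2\kappa)$. If $\lam'$ is the output, then $\lam^-+m\lam'\in\Delta_M$ has error at most $\Gamma/2$. We repeat this $O(\log K)$ times. \hfill$\Box$

\section{Proof of Theorem~\ref{thm:games}}

Let
\[
\xi:=\ep/4,\qquad T:=\lceil16\ep^{-2}\ln(mn)\rceil,\qquad R:=T+\lceil32/\ep\rceil,\qquad t:=2R^2,\qquad k:=k(\eta/28).
\]
Both players use multiplicative weights. In round $\tau=1,\dots,T$, define $y^\tau\in\Delta_m$ and $x^\tau\in\Delta_n$ by
\[
y^\tau_i\propto\prod_{\tau'<\tau}(1+\xi A_{i,j_{\tau'}}),\qquad x^\tau_j\propto\prod_{\tau'<\tau}(1-\xi A_{i_{\tau'},j}).
\]
Instead of sampling from these distributions, we choose $i_\tau$ and $j_\tau$ such that
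\begin{equation}\label{response}
(A^\top y^\tau)_{j_\tau}-4/R\ \le\ \la y^\tau,Ax^\tau\ra\ \le\ (Ax^\tau)_{i_\tau}+4/R .
\end{equation}
Let $x$ and $y$ be the empirical distributions of the $j_\tau$ and the $i_\tau$. Compare the final weight of one row with the total weight, using $u-u^2\le\ln(1+u)\le u$ for $|u|\le1/2$. This gives
\[
\max_i(Ax)_i\le\frac1T\sum_\tau(A^\top y^\tau)_{j_\tau}+\xi+\frac{\ln m}{\xi T}.
\]
In the same way,
\[
\min_j(A^\top y)_j\ge\frac1T\sum_\tau(Ax^\tau)_{i_\tau}-\xi-\frac{\ln n}{\xi T}.
\]
By \eqref{response}, the difference is at most $8/R+2\xi+\ln(mn)/(\xi T)\le\ep$.

It remains to find the indices in \eqref{response}. If $\min\{m,n\}<t^{7k}$, we compute exact best responses. This costs $O(Tmn)=\tO((m+n)\ep^{-C})$.

Otherwise, apply Lemma~\ref{lem:compress}, with $\eta/28$ in place of $\eta$, to the rows of $A/\sqrt n$ and to the columns of $A/\sqrt m$. Since $t=\tO(\ep^{-4})$, this preprocessing is within the claimed bound. We describe the choice of $j_\tau$; the choice of $i_\tau$ is symmetric.

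Let $u:=A^\top y^\tau\in[-1,1]^n$. One query gives $\tilde u$ with $\|\tilde u-u\|\le\sqrt n/R^2$. Call $j$ \emph{bad} if $|\tilde u_j-u_j|>1/R$. There are at most $n/R^2$ bad indices. Let $J$ consist of the $\lceil n/R\rceil$ indices with the smallest $\tilde u_j$, together with all $j$ such that $x_j^\tau>R/n$. Then $|J|\le2n/R+1$. We compute $u_j$ exactly for $j\in J$, and let $j_\tau$ minimize $u_j$ over $J$.

Among the $\lceil n/R\rceil$ indices with the smallest estimates, some $j'$ is not bad. So every $j\notin J$ that is not bad satisfies
\[
u_j\ge\tilde u_{j'}-1/R\ge u_{j'}-2/R\ge u_{j_\tau}-2/R .
\]
The bad indices outside $J$ have total $x^\tau$-weight at most $1/R$, and they satisfy $u_j\ge u_{j_\tau}-2$. Hence $\la x^\tau,u\ra\ge u_{j_\tau}-4/R$, as required.

A round costs $O(mn/R)+\tO((m+n)t^7)$. Since $T\le R$, all rounds together cost $O(mn)+\tO((m+n)\ep^{-C})$. \hfill$\Box$

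\section{Technical results}

\begin{lemma}\label{lem:compress}
Let $\eta>0$, let $t\ge2$ be an integer, and let $n\ge t^{7k(\eta)}$. Let $a_1,\dots,a_M\in\R^n$ satisfy $\|a_i\|^2\le2$. After $O((M+t^7)nt^{7\eta})$ deterministic operations, the following query can be answered deterministically in $O((M+t^7)n/t)$ operations: given $\lam\in\R^M$ with $\lam\ge0$, return $\tilde p$ with
\[
\Big\|\tilde p-\sum_i\lam_ia_i\Big\|\le2\|\lam\|_1/t .
\]
\end{lemma}

\begin{pf}{Lemma~\ref{lem:compress}}
Let $g:=t^7$. Add zero vectors so that the number $M'\le M+g$ of vectors is a multiple of $g$, and split the vectors into groups of size $g$. Let $X\in\R^{g\times n}$ have one group as its rows. Since $n\ge g^{k(\eta)}$, Lemma~\ref{lem:mm} computes $XX^\top$ in $O(ng^{1+\eta})$ operations.

We choose a set $J$ of at most $t^6$ rows greedily. Let $E$ be the matrix obtained from $X$ by subtracting from each row its projection onto the span of the chosen rows, and let $P:=EE^\top$. Write $P_j$ for the $j$-th column of $P$. If $P=0$, we stop. Otherwise we add a row $j$ that maximizes $\|P_j\|^2/P_{jj}$ among those with $P_{jj}>0$. This replaces $P$ by $P-P_jP_j^\top/P_{jj}$, and lowers its trace by
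\[
\frac{\|P_j\|^2}{P_{jj}}\ge\frac{\|P\|_F^2}{\mathrm{tr}\,P}\ge\frac{\|P\|^2}{2g}.
\]
The initial trace is at most $2g$, and $\|P\|$ never increases. So after $t^6$ choices, $\|E\|^2=\|P\|\le2g/t^3$. We have $X=ZX_J+E$, where $X_J$ consists of the chosen rows and $Z:=XX_J^\top(X_JX_J^\top)^{-1}$. Both $J$ and $Z$ are computed from $XX^\top$ in $O(g^3)=O(gn)$ operations, and $E$ is never formed. Summing over the groups gives the preprocessing bound.

Let $\bar E\in\R^{M'\times n}$ be obtained by stacking the matrices $E$ of all groups. Then
\[
\|\bar E\|^2\le\frac{M'}g\cdot\frac{2g}{t^3}=\frac{2M'}{t^3}.
\]
Given $\lam$, at most $M'/t$ of its entries exceed $t\|\lam\|_1/M'$. We sum the corresponding terms exactly. Let $\lam'$ be $\lam$ with these entries set to zero, so that $\|\lam'\|^2\le t\|\lam\|_1^2/M'$. For each group we add $X_J^\top(Z^\top\lam'')$, where $\lam''$ is the restriction of $\lam'$ to that group. The error is $\bar E^\top\lam'$, which has norm at most $\sqrt2\,\|\lam\|_1/t$. The cost is $O(M'n/t+M't^6)$, and $t^6\le n/t$.
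\end{pf}

\begin{thebibliography}{99}
\small
\bibitem{blss} J.~van den Brand, Y.~T. Lee, A.~Sidford and Z.~Song. Solving tall dense linear programs in nearly linear time. In \emph{STOC}, 2020.
\bibitem{bcl} S.~Bubeck, M.~B. Cohen and Y.~Li. Sparsity, variance and curvature in multi-armed bandits. In \emph{ALT}, 2018.
\bibitem{cjjs} Y.~Carmon, A.~Jambulapati, Y.~Jin and A.~Sidford. A whole new ball game: a primal accelerated method for matrix games and minimizing the maximum of smooth functions. In \emph{SODA}, 2024.
\bibitem{cjst} Y.~Carmon, Y.~Jin, A.~Sidford and K.~Tian. Variance reduction for matrix games. In \emph{NeurIPS}, 2019.
\bibitem{chw} K.~L. Clarkson, E.~Hazan and D.~P. Woodruff. Sublinear optimization for machine learning. \emph{J. ACM}, 59(5), 2012.
\bibitem{flz} J.~Fox, L.~M. Lov\'asz and Y.~Zhao. A fast new algorithm for weak graph regularity. \emph{Combin. Probab. Comput.}, 28, 2019.
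\bibitem{fw} M.~Frank and P.~Wolfe. An algorithm for quadratic programming. \emph{Naval Res. Logist. Quart.}, 3, 1956.
\bibitem{glmnet} J.~Friedman, T.~Hastie and R.~Tibshirani. Regularization paths for generalized linear models via coordinate descent. \emph{J. Stat. Softw.}, 33(1), 2010.
\bibitem{frostig} R.~Frostig, R.~Ge, S.~Kakade and A.~Sidford. Un-regularizing: approximate proximal point and faster stochastic algorithms for empirical risk minimization. In \emph{ICML}, 2015.
\bibitem{gh} D.~Garber and E.~Hazan. A linearly convergent conditional gradient algorithm with applications to online and stochastic optimization. arXiv:1301.4666, 2013.
\bibitem{gk} M.~D. Grigoriadis and L.~G. Khachiyan. A sublinear-time randomized approximation algorithm for matrix games. \emph{Oper. Res. Lett.}, 18(2), 1995.
\bibitem{guler} O.~G\"uler. New proximal point algorithms for convex minimization. \emph{SIAM J. Optim.}, 2(4), 1992.
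\bibitem{jaggi} M.~Jaggi. Revisiting Frank-Wolfe: projection-free sparse convex optimization. In \emph{ICML}, 2013.
\bibitem{kos} I.~Karmarkar, L.~O'Carroll and A.~Sidford. Solving matrix games with near-optimal matvec complexity. arXiv:2601.02347, 2026.
\bibitem{karmarkar} N.~Karmarkar. A new polynomial-time algorithm for linear programming. \emph{Combinatorica}, 4, 1984.
\bibitem{ks} G.~Kornowski and O.~Shamir. The oracle complexity of simplex-based matrix games. arXiv:2412.06990.
\bibitem{liberty} E.~Liberty. Simple and deterministic matrix sketching. In \emph{KDD}, 2013.
\bibitem{catalyst} H.~Lin, J.~Mairal and Z.~Harchaoui. A universal catalyst for first-order optimization. In \emph{NeurIPS}, 2015.
\bibitem{loginov} T.~Loginov, A.~Gasnikov, Y.~Dorn, A.~Shestakov, N.~Tupitsa, O.~Osmanov and D.~Dvinskikh. The complexity of convex optimization with mismatched geometry. arXiv:2609.32910, 2026.
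\bibitem{lr} G.~Lotti and F.~Romani. On the asymptotic complexity of rectangular matrix multiplication. \emph{Theoret. Comput. Sci.}, 23:171--185, 1983.
\bibitem{mairal} J.~Mairal. Incremental majorization-minimization optimization with application to large-scale machine learning. \emph{SIAM J. Optim.}, 25(2), 2015.
\bibitem{mbgm} D.~Mart\'inez-Rubio, B.~Bullins, C.~Guzm\'an and M.~Molina. Near-optimal acceleration for smooth $\ell_p/\ell_q$ nondual convex first-order oracle optimization. arXiv:2609.21880, 2026.
\bibitem{mw} R.~Mazumder and H.~Wang. A cyclic coordinate descent method for convex optimization on polytopes. arXiv:2303.07642, 2023.
\bibitem{nesterov05} Y.~Nesterov. Smooth minimization of non-smooth functions. \emph{Math. Program.}, 103, 2005.
\bibitem{nesterov12} Y.~Nesterov. Efficiency of coordinate descent methods on huge-scale optimization problems. \emph{SIAM J. Optim.}, 22(2), 2012.
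\bibitem{nutini} J.~Nutini, M.~Schmidt, I.~Laradji, M.~Friedlander and H.~Koepke. Coordinate descent converges faster with the Gauss-Southwell rule than random selection. In \emph{ICML}, 2015.
\bibitem{ouyang} Y.~Ouyang. An $O(1/T^3)$ algorithm for minimizing convex quadratic functions over the $L_1$ ball. arXiv:2609.10314, 2026.
\bibitem{pena} J.~Pe\~na and D.~Rodr\'iguez. Polytope conditioning and linear convergence of the Frank-Wolfe algorithm. \emph{Math. Oper. Res.}, 44(1), 2019.
\bibitem{sdca} S.~Shalev-Shwartz and T.~Zhang. Stochastic dual coordinate ascent methods for regularized loss minimization. \emph{J. Mach. Learn. Res.}, 14, 2013.
\bibitem{stich} S.~U. Stich, A.~Raj and M.~Jaggi. Approximate steepest coordinate descent. In \emph{ICML}, 2017.
\bibitem{sunye} R.~Sun and Y.~Ye. Worst-case complexity of cyclic coordinate descent: $O(n^2)$ gap with randomized version. \emph{Math. Program.}, 185, 2021.
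\bibitem{wright} S.~J. Wright. Coordinate descent algorithms. \emph{Math. Program.}, 151, 2015.
\end{thebibliography}

\end{document}
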